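\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{{\rm D}}
\newcommand{\CE}{{\rm CE}}
\newcommand{\I}{{\rm I}}
\newcommand{\II}{{\rm II}}
\newcommand{\one}{{\bf 1}}

\begin{document}
\title{A Classification of the Superposition and Decimation Identities
for the ${\rm Sine}_\beta$ Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all identities in law between processes formed by superposing
finitely many independent ${\rm Sine}_\beta$ processes, of arbitrary Dyson
indices and densities, and retaining every $r$-th point. They form a single
family, indexed by two positive integers, which contains the relations of
Dyson and Gunson, of Mehta and Dyson, and of Forrester. In particular a
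superposition of three or more spectra takes part in no such identity.
\end{abstract}
\maketitle

Two exact relations between random matrix ensembles date from the first years
of the subject. Let $\CE_n(\kappa)$ be the circular ensemble of Dyson index
$\beta=2\kappa$, whose $n$ angles have a density proportional to
$\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^{2\kappa}$. Write $\cup$ for the
superposition of independent spectra, and $\D_r$ for the decimation which
retains every $r$-th point, each of the $r$ ways of doing so being equally
likely. Then
\begin{equation}
  \D_2\bigl(\CE_n(\tfrac12)\cup\CE_n(\tfrac12)\bigr)=\CE_n(1),\qquad
  \D_2\,\CE_{2n}(\tfrac12)=\CE_n(2).
\label{classical}
\end{equation}
The first was conjectured by Dyson \cite{Dy} and proved by Gunson \cite{Gu} in
1962, and the second is due to Mehta and Dyson \cite{MD}. More than forty years
later Forrester \cite{Fo09}, following a suggestion of Vir\'ag, extended the
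second to
\begin{equation}
  \D_r\,\CE_{rn}(1/r)=\CE_n(r).
\label{forrester}
\end{equation}

How many relations of this kind are there? Forrester and Rains \cite{FR}
classified the weights on the line which admit analogues of (\ref{classical}),
but there the Dyson indices, the number of spectra and the period $r$ are held
fixed; see \cite{Fo24} for a survey. Here we let all three vary, on both sides
of the relation, and answer the question completely in the bulk limit. The
matter has a practical side. The higher order spacings of superposed spectra are
used to count the hidden symmetry sectors of a quantum system, by comparison with
a single $\beta$-ensemble \cite{TS}, and exact extensions of the Dyson--Gunson
relation to three or more orthogonal ensembles have been conjectured on numerical
grounds \cite{Bh}. We shall see that no such extension exists.

Let us fix the setting. When its angles are multiplied by $n/2\pi\rho$, the
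ensemble $\CE_n(\kappa)$ converges in law to a stationary point process
$S(\kappa,\rho)$ of density $\rho$ \cite{KS}. Up to scale this is the process
${\rm Sine}_{2\kappa}$ of \cite{VV}, as shown in \cite{Na}. By a \emph{scheme}
we mean an integer $r\geq1$ together with an unordered list of $k\geq1$ pairs of
positive numbers,
\[
  {\bf s}=\bigl(r;(\kappa_1,\rho_1),\dots,(\kappa_k,\rho_k)\bigr),\qquad
  \rho_1+\dots+\rho_k=r ,
\]
the last condition being only a choice of the unit of length. It defines the
process
\[
  \Xi({\bf s})=\D_r\bigl(S(\kappa_1,\rho_1)\cup\dots\cup S(\kappa_k,\rho_k)\bigr).
\]
For positive integers $p,q$, not necessarily coprime, we single out
\[
  \I_{p,q}=\Bigl(q;\bigl(\tfrac pq,q\bigr)\Bigr),\qquad
  \II_{p,q}=\Bigl(p+q;\bigl(\tfrac p{p+q},q\bigr),\bigl(\tfrac q{p+q},p\bigr)\Bigr).
\]

\begin{proposition}\label{main}
For two distinct schemes ${\bf s},{\bf s}'$ the following are equivalent.
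\begin{itemize}
\item[(a)] $\Xi({\bf s})$ and $\Xi({\bf s}')$ have the same law.
\item[(b)] For each $t>0$ their numbers of points in $[0,t]$ have the same law.
\item[(c)] Both schemes belong to $\{\I_{p,q},\I_{q,p},\II_{p,q}\}$ for some $p,q$.
\end{itemize}
\end{proposition}

Clearly (a) implies (b). To pass from (b) to (c) we examine the event that more
than $l$ points fall in a very short interval. The constant in its probability is
a sum of products of gamma functions, and the scheme can be read from the Stokes
phenomenon of this constant as $l\to\infty$. That (c) implies (a) will be shown
afterwards, at finite $n$.

We use Selberg's integral in the form
\begin{equation}
\begin{split}
  S_m(a)&:=\int_{0<t_1<\dots<t_m<1}\prod_j t_j^{a-1}\prod_{i<j}(t_j-t_i)^{2\kappa}\,dt\\
  &=\prod_{j=0}^{m-1}
    \frac{\Gamma(a+j\kappa)\Gamma(1+j\kappa)\Gamma((j+1)\kappa)}
         {\Gamma(a+1+(m+j-1)\kappa)\Gamma(\kappa)} ,
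\end{split}
\label{selberg}
\end{equation}
and two cases of Morris' integral \cite[Ch.~4]{Fo10}. With
$\gamma_j=\Gamma(1+\kappa j)$, the normalisation of $\CE_n(\kappa)$ with respect
to $\prod d\theta_j/2\pi$ is $\gamma_n/\gamma_1^n$, and its characteristic
polynomial $\Lambda(\theta)=\prod_j(e^{i\theta}-e^{i\theta_j})$ has
$\E|\Lambda(0)|^{2\kappa m}=\prod_{j=0}^{n-1}\gamma_j\gamma_{j+2m}/\gamma_{j+m}^2$.
Fine asymptotics for merging points of ${\rm Sine}_\beta$ are studied in
\cite{Fa}; the following elementary version is all we need.

\begin{proposition}\label{short}
Let $N(t)$ count the points of $S(\kappa,1)$ in $[0,t]$, and put
$\varepsilon(m)=m+\kappa m(m-1)$. There are constants $b(m)>0$ such that
$\E\binom{N(t)}m\leq b(m)t^{\varepsilon(m)}$ for all $m\geq0$, and
\[
  \E\binom{N(t)}m=b(m)t^{\varepsilon(m)}\bigl(1+O(t^2)\bigr),\qquad t\to0,
\]
if $\kappa m\geq1$. For $m\geq1$ and $x=\kappa m$ they satisfy
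\begin{equation}
\begin{split}
  \frac{b(m+1)}{b(m)}&=\kappa(2\pi\kappa)^{2x}
     \frac{\Gamma(1+x)^4}{\Gamma(1+2x)\Gamma(2+2x)}\,\mu_\kappa(x),\\
  \mu_\kappa(x)&:=\frac{\Gamma(x+\kappa)\Gamma(x+2-\kappa)}
                       {\Gamma(2x+1+\kappa)\Gamma(2x+2-\kappa)} .
\end{split}
\label{ratio}
\end{equation}
\end{proposition}

\begin{proof}
The corresponding binomial moment for $\CE_n(\kappa)$ is
\[
  \binom nm\frac{\gamma_1^m\gamma_{n-m}}{\gamma_n}
  \int_{[0,2\pi t/n]^m}\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^{2\kappa}\;
  \E\prod_j F(\theta_j)^{2/m}\;\prod_j\frac{d\theta_j}{2\pi},
\]
where $F=|\Lambda|^{\kappa m}$ and $\Lambda$ belongs to $\CE_{n-m}(\kappa)$. By
the inequality of the means and Kober's converse to it \cite{Ko},
\[
  0\leq\frac1m\sum_jF(\theta_j)^2-\prod_jF(\theta_j)^{2/m}
   \leq{\rm const}\sum_{i<j}\bigl(F(\theta_i)-F(\theta_j)\bigr)^2 .
\]
By rotation invariance the expectation in the integrand is therefore at most
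\[
  \E F(0)^2\sim(\kappa n)^{\kappa m^2}\prod_{j=0}^{m-1}\gamma_j/\gamma_{m+j}.
\]
If $\kappa m\geq1$, H\"older's inequality and Bernstein's inequality
$\|\Lambda'\|\leq n\|\Lambda\|$ in $L^{2\kappa m}$ give
$\E F'(\theta)^2\leq(\kappa mn)^2\,\E F(0)^2$, so the expectation equals
$\E F(0)^2(1+O(t^2))$ uniformly in $n$. All moments of the count are bounded in
$n$, so they converge. This gives both estimates, with
\[
  b(m)=(2\pi\kappa)^{\kappa m(m-1)}\gamma_1^m\,S_m(1)\prod_{j=0}^{m-1}\gamma_j/\gamma_{m+j},
\]
and (\ref{ratio}) follows from (\ref{selberg}).
\end{proof}

To a scheme we attach the numbers
\[
  c=\frac r{\sum_j1/\kappa_j},\qquad a_j=\frac c{\kappa_j},\qquad
  y_j=\kappa_j\rho_j,\qquad
  \chi=\frac13\sum_j\Bigl(\kappa_j+\frac1{\kappa_j}-3\Bigr),
\]
so that $\sum a_j=r$. A subscript $j$ on $b$ or $\varepsilon$ refers to
$\kappa_j$, and primes will refer to ${\bf s}'$. If $m_j=a_jl+\delta_j$ and
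$\sum\delta_j=1$ then $\sum\varepsilon_j(m_j)={\mathcal E}(l)+\varphi(\delta)$,
where
\[
  {\mathcal E}(l)=crl^2+\bigl(r-c(k-2)\bigr)l+1,\qquad
  \varphi(\delta)=\sum_j\kappa_j\delta_j(\delta_j-1).
\]
For an integer $l$ call $\delta$ admissible if $\sum\delta_j=1$ and all the $m_j$
are integers. The minimum $g(l)$ of $\varphi$ over admissible $\delta$ is bounded
in $l$. We put
\[
  T(l,\delta)=\prod_jb_j(m_j)\rho_j^{\varepsilon_j(m_j)} .
\]

Let $M$ and $N$ be the numbers of points in $[0,t]$ after and before decimation.
Then $\E(M-l)_+=r^{-1}\E(N-lr)_+$, and $(N-lr)_+$ differs from $\binom N{lr+1}$ by
at most $(lr+2)\binom N{lr+2}$. Expand these binomial coefficients over the $k$
spectra and apply Proposition \ref{short}. For each large $l$ the result is
\begin{equation}
  \E(M-l)_+=\frac1r\sum_\delta T(l,\delta)\,t^{{\mathcal E}(l)+\varphi(\delta)}
            +O\bigl(t^{{\mathcal E}(l)+g(l)+2}\bigr),\qquad t\to0,
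\label{expansion}
\end{equation}
summed over the admissible $\delta$ with $\varphi(\delta)<g(l)+2$. Indeed these
$\delta$ are bounded, so all their $m_j$ are large, while in a term with $lr+2$
points the removal of one from the most numerous spectrum lowers the exponent by
more than $2$. As $T>0$, condition (b) forces ${\mathcal E}={\mathcal E}'$, that is
\begin{equation}
  cr=c'r',\qquad r-c(k-2)=r'-c'(k'-2).
\label{exponents}
\end{equation}

The remaining information lies in $T$. Solving (\ref{ratio}) by Barnes' double
gamma function extends $b(m)$ to large real $m$, and hence $T$ to real $\delta$
and large real $l$. Put $u=1/c$, $v_j=1/a_j$ and
\begin{equation}
\begin{split}
  \psi_j(s)&=2+2\cosh(u-v_j)s-2\cosh\frac{us}2-2\cosh\frac{v_js}2
             -2\cosh\frac{(u-v_j)s}2,\\
  Z(s,\delta)&=\frac1{e^{us}-1}\sum_j\frac{\psi_j(s)e^{-\delta_jv_js}}{1-e^{-v_js}} .
\end{split}
\label{Z}
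\end{equation}
The formula $(\log\Gamma)'''(x)=-\int_0^\infty s^2e^{-xs}(1-e^{-s})^{-1}ds$,
applied to each factor of (\ref{ratio}) at $m=m_j$, gives
\[
  \partial_l^3\log\frac{b_j(m_j+1)}{b_j(m_j)}
  =-\int_0^\infty s^2e^{-ls}\,\frac{\psi_j(s)e^{-\delta_jv_js}}{e^{us}-1}\,ds ,
\]
and thus $\partial_l^3\log T=\int_0^\infty s^2e^{-ls}Z\,ds$. The constant term of
the Laurent series of $e^{-ls}Z$ at $s=0$ is $\chi-\sum\varepsilon_j(m_j)$. Let
$Z^\flat$ be $Z$ less its Laurent terms of order $\leq0$. Three integrations give
\begin{equation}
\begin{split}
  T(l,\delta)&=e^{A_2l^2+A_1(\delta)l+A_0(\delta)}\;
               l^{\,\chi-\sum\varepsilon_j(m_j)}\;f^+(l,\delta),\\
  f^\pm(l,\delta)&:=\exp\Bigl(-\int_0^{\pm\infty}e^{-ls}Z^\flat(s,\delta)\frac{ds}s\Bigr).
\end{split}
\label{form}
\end{equation}
Here $A_1,A_0$ are polynomials in $\delta$, and Stirling's formula in
(\ref{ratio}) shows that
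\begin{equation}
  A_2=cr\Bigl(\frac32+\log\frac\pi8\Bigr)+c\sum_ja_j\log\frac{\rho_j}{a_j} .
\label{A2}
\end{equation}

The poles of $Z$ are purely imaginary, and away from the imaginary axis it grows
at most exponentially. So $f^+$ and $f^-$ are the Borel sums, in the directions
$0$ and $\pi$, of one series $1+O(1/l)$, whose coefficients are polynomials in
$\delta$. Recall that the Borel sums in a given direction form an algebra, closed
under inversion of series with nonzero constant term, and that each is determined
by its asymptotic series \cite{Ba}. Turning the rays of integration to the
arguments $-\pi/4$ and $-3\pi/4$, we may compare $f^+$ and $f^-$ at $l=ih$,
$h\to+\infty$. For any $\tau_0>0$ the residue theorem gives
\begin{equation}
  \log\frac{f^+}{f^-}=2\pi i\sum_{0<\tau\leq\tau_0}\;
  \mathop{\rm Res}_{s=-2\pi i\tau}\frac{e^{-ihs}Z(s,\delta)}s+o(e^{-2\pi\tau_0h}).
\label{stokes}
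\end{equation}
We call a pole at $s=-2\pi i\tau$ a pole at $\tau$. If it is simple with residue
$R$ it contributes $-(R/\tau)e^{-2\pi\tau h}$, and if it is double it contributes
a term of exact order $he^{-2\pi\tau h}$. The poles lie among the multiples of $c$
and of the $a_j$. What makes them useful is that
\begin{equation}
  \psi_j=4+2\cos(2\pi a_j/c)\ \text{ at }\tau=a_j,\qquad
  \psi_j=4+2\cos2\pi\kappa_j\ \text{ at }\tau=c,
\label{positive}
\end{equation}
and both values are positive.

Let $\one_i$ be the $i$-th unit vector. By (\ref{ratio}), with $x=cl$,
\begin{equation}
  T(l,\one_i)=T(l,0)\,\frac{(2\pi)^{2x}\Gamma(1+x)^4}{\Gamma(1+2x)\Gamma(2+2x)}\;
              y_i^{2x+1}\mu_{\kappa_i}(x).
\label{unit}
\end{equation}
Divide the indices into \emph{classes} according to the value of $y_i$. The
quotient of any two of the $\mu_\kappa(x)$ tends to $1$ as $x\to\infty$, so the
terms of one class are asymptotically equal, while different classes have
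different $A_1$.

\begin{proposition}\label{classes}
Under {\rm(b)} there is a bijection $J\mapsto J'$ between the classes of ${\bf s}$
and those of ${\bf s}'$ such that, for all large real $l$,
\begin{equation}
  \frac1r\sum_{i\in J}T(l,\one_i)=\frac1{r'}\sum_{i\in J'}T'(l,\one_i).
\label{classsum}
\end{equation}
Consequently $A_2=A_2'$, $\chi=\chi'$, and for both signs
\begin{equation}
  \frac1{|J|}\sum_{i\in J}f^\pm(l,\one_i)=\frac1{|J'|}\sum_{i\in J'}f'^\pm(l,\one_i).
\label{mean}
\end{equation}
\end{proposition}

\begin{proof}
For an integer $l$ let $\Theta_l=(\vartheta,\vartheta')$ be the displacement from
$(la,la')$ to the nearest integer vector. The closure of the multiples of $(a,a')$
in the torus is a closed subgroup. Hence there is a linear space $V$, possibly
zero, which contains all sufficiently small $\Theta_l$, and each small point of
$V$ is a limit of $\Theta_l$ along some sequence $l\to\infty$.

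On integer vectors of sum $1$, the function $\varphi$ vanishes at the $\one_i$ and
is at least $2\min\kappa_j$ elsewhere. So when $\Theta_l$ is small, the terms of
(\ref{expansion}) with $\varphi$ near $0$ are those with
$\delta=\vartheta+\one_i$. Adding their coefficients we find that
\begin{equation}
  \frac1r\sum_iT(l,\vartheta+\one_i)-\frac1{r'}\sum_iT'(l,\vartheta'+\one_i)=0 .
\label{difference}
\end{equation}

Now regard the left side as a function of independent variables $l$ and
$\Theta\in V$. Remove the common factor $l^{-{\mathcal E}(l)}$, and group the terms
which have the same $A_2$ and the same function $A_1$ on $V$. We claim that each
group vanishes identically. Apart from its exponential, a group has an asymptotic
expansion, locally uniform in $\Theta$, in monomials $w(\Theta)l^{\lambda(\Theta)}$
with analytic $w$ and distinct polynomials $\lambda$. If every $w$ is zero then the
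group vanishes, since the terms whose exponents differ by integers add up to a
power of $l$ times a Borel sum with zero series. Suppose some groups do not vanish.
Choose a small $\Theta_0\in V$ at which no nonzero $w$ vanishes, and at which
distinct functions $A_1$, and distinct functions $\lambda$, take distinct values.
Near $\Theta_0$ a single monomial of a single group dominates as $l\to\infty$. This
contradicts (\ref{difference}) along a sequence with $\Theta_l\to\Theta_0$, and
proves the claim.

Setting $\Theta=0$, the terms with any given values of $A_2$ and $A_1$ cancel.
Since $T,T'>0$ this is (\ref{classsum}). By (\ref{form}) it implies $A_2=A_2'$,
$\chi=\chi'$ and (\ref{mean}) for $f^+$. The identity passes to the formal series,
and from there to $f^-$.
\end{proof}

\begin{proof}[Proof that {\rm(b)} implies {\rm(c)}]
Suppose first that $r>r'$, so that $c<c'$ by (\ref{exponents}). Let $\tau$ be the
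least of $c$, the $a_j$ and the $a_j'$. No pole lies between $0$ and $\tau$.
Subtracting the two identities (\ref{mean}) and using (\ref{stokes}), we see that
the mean contribution of the pole at $\tau$ is, to leading order, the same for $J$
as for $J'$.

If $\tau<c$ then by (\ref{Z}) and (\ref{positive}) every $Z(s,\one_i)$ has at most a
simple pole at $\tau$, with residue
\begin{equation}
  \#\{j:a_j=\tau\}\;\tau\Bigl(4+2\cos\frac{2\pi\tau}c\Bigr)
  \Bigl(-\frac12+\frac i2\cot\frac{\pi\tau}c\Bigr),
\label{residue}
\end{equation}
and likewise for ${\bf s}'$. The two residues are equal and not both zero, so
$\cot(\pi\tau/c)=\cot(\pi\tau/c')$. This is impossible as $0<\tau/c'<\tau/c<1$.

Hence $\tau=c$. The primed form of (\ref{residue}) still applies, so on that side
the pole is at most simple and its residue has real part $\leq0$. No $a_j$ can
equal $c$, for then all the $Z(s,\one_i)$ would have a double pole with the same
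leading coefficient. Thus $0<\kappa_j<1$, and the residue of $Z(s,\one_i)$ is
\[
  c\Bigl(\sum_j\frac{\psi_j}{1-e^{2\pi i\kappa_j}}-\psi_i\Bigr),
  \qquad\text{with real part}\quad c\Bigl(\frac12\sum_j\psi_j-\psi_i\Bigr).
\]
These real parts have a sum $\leq0$ over each class. Adding over the classes gives
$(k-2)\sum\psi_j\leq0$, so $k\leq2$ by (\ref{positive}). Then
$0<r-r'=c(k-2)-c'(k'-2)$ shows that $k'=1$.

Write $q=r'$ and $p=c'$, so that $\kappa'_1=p/q$ and $cr=pq$. If $k=1$ then
(\ref{exponents}) gives $r=p$ and $c=q$, and the schemes are $\I_{q,p}$ and
$\I_{p,q}$. If $k=2$ it gives $r=p+q$, so $p$ is again an integer, and
\[
  \frac1{\kappa_1}+\frac1{\kappa_2}=\frac rc=\frac pq+\frac qp+2 .
\]
Now $\chi=\chi'$ reduces to $\kappa_1+\kappa_2=1$, whence
$\{\kappa_1,\kappa_2\}=\{p/r,q/r\}$. Finally $A_2=A_2'$ and (\ref{A2}) give
$\sum a_j\log(\rho_j/a_j)=0$. As $\sum\rho_j=\sum a_j$, strict concavity of the
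logarithm forces $\rho_j=a_j$. Thus ${\bf s}=\II_{p,q}$ and ${\bf s}'=\I_{p,q}$.

It remains to show that $r=r'$ implies ${\bf s}={\bf s}'$. In this case $c=c'$ and
$k=k'$, and we begin with the Dyson indices. Put
$g_i^\pm=f^\pm(l,\one_i)/f^\pm(l,0)$. By (\ref{mean}), for any class $J$,
\begin{equation}
  \frac{f^+(l,0)\,f'^-(l,0)}{f^-(l,0)\,f'^+(l,0)}
  =\frac{\sum_{J'}g_i'^+}{\sum_{J'}g_i'^-}\cdot\frac{\sum_Jg_i^-}{\sum_Jg_i^+} .
\label{quotient}
\end{equation}
Suppose the lists $(a_j)$ and $(a_j')$ differ, and let $\tau_0$ be the least entry
left after common entries have been cancelled. Below $\tau_0$ the function
$Z(s,0)-Z'(s,0)$ has only simple poles, at multiples of $c$. By (\ref{positive})
it has at $\tau_0$ a simple pole if $\tau_0\notin c\Z$ and a double pole if
$\tau_0\in c\Z$. At $l=ih$ the left side of (\ref{quotient}) is therefore
\[
  \sum_{0\leq nc<\tau_0}C_ne^{-2\pi nch}+\bigl(C+o(1)\bigr)h^\iota e^{-2\pi\tau_0h},
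\]
with constants $C_n$ and $C\neq0$, where $\iota=1$ if $\tau_0\in c\Z$ and $\iota=0$
otherwise. On the other hand $g_i^\pm$ arises from
$Z(s,\one_i)-Z(s,0)=-\psi_i/(e^{us}-1)$, all of whose poles are simple and at
multiples of $c$. So the right side is
\[
  \sum_{0\leq nc\leq\tau_0}G_n(ih)e^{-2\pi nch}+o(e^{-2\pi\tau_0h}),
\]
where the $G_n$ are polynomials in the $g_i^-/\sum_Jg_j^-$ and their primed
versions, and hence are bounded Borel sums. Taking each $n<\tau_0/c$ in turn,
$G_n-C_n$ is exponentially small, so it has zero series and vanishes identically.
The terms at $\tau_0$ then disagree. This contradiction shows that the lists
$(\kappa_j)$ and $(\kappa_j')$ coincide.

For the densities we use a theorem of Holcomb and Valk\'o \cite{HV}: the count
$N(t)/t$ of $S(\kappa,1)$ obeys a large deviation principle of speed $t^2$ with
good rate function $\kappa I$, where $I$ is independent of $\kappa$ and
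$0<I(0)<\infty$. The function $L(\lambda)=\inf_{x\geq0}(\lambda x+I(x))$ rises
continuously from $0$ to $I(0)$ on $[0,\infty)$, and by Varadhan's lemma
\[
  -\lim_{t\to\infty}t^{-2}\log\E\,e^{-\lambda trM}
  =\sum_j\frac{y_j^2}{\kappa_j}L(\lambda/y_j).
\]
Integrate $\lambda^{i\sigma}$ against the differential of the right side. As
$\int\lambda^{i\sigma}dL(\lambda)\neq0$ for small real $\sigma$, the exponential
sum $\sum y_j^{2+i\sigma}/\kappa_j$ is the same for both schemes. Therefore
\begin{equation}
  \sum_{j:\,y_j=y}1/\kappa_j=\sum_{j:\,y_j'=y}1/\kappa_j'\qquad\text{for each }y>0.
\label{ldp}
\end{equation}
It follows that $T(l,0)/T'(l,0)=(\prod y_j'/\prod y_j)^x$. The largest $y$ is the
same on both sides, so by (\ref{unit}) and (\ref{classsum}) this quotient is $1$,
and
\begin{equation}
  \sum_{j:\,y_j=y}\mu_{\kappa_j}(x)=\sum_{j:\,y_j'=y}\mu_{\kappa_j'}(x)
  \qquad\text{for each }y>0.
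\label{musum}
\end{equation}

The only linear relation among the $\mu_\kappa$ is $\mu_1=\mu_2$. Indeed no
$\kappa>2$ can occur in a relation, since the largest would contribute an
uncancelled pole at $x=\kappa-2$. The $\mu_\kappa$ are hypergeometric terms, so a
relation splits into relations among terms with rational quotients. For such terms
the divisors of $\mu_\kappa(x+1)/\mu_\kappa(x)$ agree modulo $\Z$, and the sum of
$e^{2\pi ix}$ over this divisor is $2\cos2\pi\kappa$. Besides $\{1,2\}$ this leaves
the sets $\{\kappa,1-\kappa,1+\kappa,2-\kappa\}$ with $0<\kappa\leq\frac12$, where
the quotients by $\mu_\kappa$ are
\[
  1,\qquad\frac{x+\kappa}{x+1-\kappa},\qquad
  \frac{(x+\kappa)(2x+1-\kappa)}{(x+1-\kappa)(2x+1+\kappa)},\qquad
  \frac{2x+\kappa}{2x+2-\kappa}.
\]
Their poles show these to be independent; for $\kappa=\frac12$ only the first and
last are needed. So (\ref{musum}) determines the multiplicity of each pair
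$(\kappa,y)$, except that for $\kappa=1,2$ it gives only the sum of the two
multiplicities. These are separated by (\ref{ldp}). Hence ${\bf s}={\bf s}'$.
\end{proof}

We turn to the existence of the identities, and work first on the half line.
Consider a scheme of type $\I$ or $\II$, and denote its period by $d$. For each of
its pairs $(\kappa,\rho)$ take a species of $\rho n$ points on $(0,\infty)$ with
weight
\[
  \prod_jx_j^{\alpha/d+\kappa-1}\prod_{i<j}|x_i-x_j|^{2\kappa},\qquad\alpha>0 .
\]
For $0<z_1<\dots<z_n$ let $H(z)$ be the integral of the total weight over the
configurations whose $ld$-th smallest point is $z_l$, $l=1,\dots,n$. The $d$ points
in $(z_{l-1},z_l]$, where $z_0=0$, form the $l$-th \emph{block}. In $\II_{p,q}$ we
call the species $X$ and $Y$, with $\kappa_1=p/d$ and $\kappa_2=q/d$. The weight of
$ql+\delta$ points $X$ and $pl-\delta$ points $Y$, differentials included, is
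homogeneous of degree
\begin{equation}
  l\alpha+pql^2+\delta^2 .
\label{degree}
\end{equation}
In type $\I$ there is only the species $Y$, and the weight of $ld$ points has
degree (\ref{degree}) with $\delta=0$. We give the arguments for type $\II$; for
type $\I$ one deletes $X$ and sets all the excesses, $\delta_l$ and $h_l$ below,
to zero.

The next result rests on a cancellation at roots of unity. For one species this
cancellation, and its use together with a count of degrees, are taken from
Forrester's proof of (\ref{forrester}) \cite{Fo09}. We keep track of the phases by
the algebra of screening currents, as in \cite{Fe}.

\begin{proposition}\label{poly}
If $p,q$ are coprime then $H(z)=P(z)\prod_lz_l^{\alpha+pq-1}$, where $P$ is a
symmetric polynomial, homogeneous of degree $pqn(n-1)$.
\end{proposition}

\begin{proof}
The number $\omega=e^{2\pi i\kappa}$ of the species $Y$ is a primitive $d$-th root
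of unity, and that of $X$ is $\omega^{-1}$. Let a word in letters $X(t),Y(t)$, with
distinct real arguments, stand for the point mass at that configuration, multiplied
by $e^{2\pi i\kappa}$ for each pair of like letters whose arguments increase from
left to right. Integrals of words are complex measures on configurations, and we
multiply them by concatenation.

Put $\xi=\int_0^zX(t)dt$ and $\eta=\int_0^zY(t)dt$. These commute. Moreover
$\eta^j$ is $[j]_\omega!=\prod_{i\leq j}(1+\omega+\dots+\omega^{i-1})$ times
Lebesgue measure on $j$-point sets, and similarly for $\xi$ with $\omega^{-1}$. In
particular
\begin{equation}
  \prod_{j=0}^{d-1}(\eta+\omega^j\xi)=\eta^d-(-\xi)^d=0\qquad(d>1).
\label{nil}
\end{equation}
By the $q$-binomial theorem, Lebesgue measure on all configurations of $m<d$ points
in $(0,z)$ is
\[
  L_m=\sum_j\frac{\xi^j\eta^{m-j}}{[j]_{\omega^{-1}}!\,[m-j]_\omega!}
     =\frac1{[m]_\omega!}\prod_{j=0}^{m-1}(\eta+\omega^j\xi).
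\]
We also have
\begin{equation}
\begin{split}
  (\eta+\omega^j\xi)X(z)&=X(z)(\eta+\omega^{j-1}\xi),\\
  (\eta+\omega^j\xi)Y(z)&=\omega Y(z)(\eta+\omega^{j-1}\xi).
\end{split}
\label{exchange}
\end{equation}
Let $\Phi(z)=(X(z)+Y(z))L_{d-1}$. For $0<m<d$ the factor $\eta+\xi$ of $L_m$ is
carried by (\ref{exchange}) into the one factor of (\ref{nil}) missing from
$L_{d-1}$, so $L_m\Phi(z)=0$. Thus in $\Phi(z')\Phi(z)$, $z<z'$, the terms in which
some points of the left factor lie below $z$ cancel. It follows that
$\Phi(z_n)\cdots\Phi(z_1)$ is the \emph{positive} measure which defines $H$.

Write the points of $\Phi(z_l)$ as $z_lt$, $0<t\leq1$, and let $q+h_l$ of them be of
species $X$. For complex $z$ define
\begin{equation}
  P(z)=\sum_{h_1+\dots+h_n=0}\ \prod_lz_l^{h_l^2}\int
  \prod_{l<l'}\Bigl\{z_{l'}^{2(pq+h_lh_{l'})}
  \prod\bigl(t'-tz_l/z_{l'}\bigr)^{2\kappa}\Bigr\}\,d\pi_h .
\label{P}
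\end{equation}
The inner product is over like pairs from the factors $l$ and $l'$, the powers are
principal, and the finite measure $\pi_h$ is the product of the weights of the
separate factors at $z_l=1$. If the $z_l$ approach the positive axis with
$\arg z_1<\dots<\arg z_n$, the phases become those of $\Phi(z_n)\cdots\Phi(z_1)$,
and by (\ref{degree}) the limit is $H/\prod z_l^{\alpha+pq-1}$.

The function (\ref{P}) is holomorphic where no ratio $z_l/z_{l'}$ lies in
$[0,\infty]$, and is bounded by a polynomial in $|z|$. The sum of the $\kappa$ in a
brace is the integer $pq+h_lh_{l'}$. So the brace is unchanged on exchanging the
roles of $l$ and $l'$, as one sees at negative ratios, and $P$ is symmetric. Now let
$z_1/z_2$ approach a point of $(0,1)$, the other ratios being generic. The limits
from the two sides are integrals of one and the same function against
$\Phi(|z_2|)\Phi(|z_1|)$ and against its complex conjugate. This measure is
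positive, so they agree. By symmetry and Morera's theorem $P$ is entire in each
variable, and hence a polynomial of bounded degree in each. Lagrange interpolation
at generic nodes shows that it is a polynomial, and its degree follows from
(\ref{degree}).
\end{proof}

\begin{proposition}\label{same}
For coprime $p,q$, fixed $n$ and all large $\alpha$, the polynomials $P$ of
$\I_{p,q}$, $\I_{q,p}$ and $\II_{p,q}$ are proportional.
\end{proposition}

\begin{proof}
As $z_{l+1}\to z_l$ the $d+1$ points of $[z_l,z_{l+1}]$ coalesce. If $q+j$ of them
are of species $X$, their contribution vanishes to order $pq+p+q-1+j(j-1)$; in type
$\I$ the order is $pq+p+q-1$. For $p=1$ the polynomial $P$ is therefore divisible
by $\prod_{l<l'}(z_l-z_{l'})^{2q}$, and by degree it is a constant multiple of this
product. This settles $p=1$. Whenever $p$ divides $q$, the function $H$ with data
$(p,q,\alpha,n)$ is obtained from that with data $(1,q/p,\alpha/p,pn)$ by
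integrating out variables. So the three functions $H$ are proportional for all such
pairs. These pairs are Zariski dense in the $(p,q)$-plane, and we shall interpolate.

Put $w_l=z_l/z_{l+1}$. We claim that for any $K$, all positive integers $p,q$ and
$\alpha\geq\alpha_0(p,q,n,K)$,
\begin{equation}
  H={\rm const}\prod_lz_l^{\alpha+pq(2l-1)-1}
  \Bigl(1+\sum_{0<|\nu|\leq K}R_\nu w^\nu+O(|w|^{K+1})\Bigr),\qquad w\to0,
\label{series}
\end{equation}
where each $R_\nu$ is a rational function of $(p,q,\alpha)$ whose denominator, at any
fixed positive $p,q$, is a nonzero polynomial in $\alpha$. Granting this, the $R_\nu$
of the three schemes agree on a Zariski dense set, and so agree identically. For
coprime $p,q$ the bracket is, by Proposition \ref{poly}, a Laurent polynomial of
degree bounded independently of $\alpha$. Taking $K$ large then completes the proof.

To prove the claim let the first $l$ blocks contain $ql+\delta_l$ points $X$, with
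$\delta_0=\delta_n=0$, and write the points of block $l$ as $z_lt$. By
(\ref{degree}) this produces the prefactor of (\ref{series}) times
$\prod w_l^{\delta_l^2}$, so only $|\delta_l|\leq\sqrt K$ matter. For $x<x'$ in
different blocks expand $x'^{2\kappa}(1-x/x')^{2\kappa}$ to order $K$, the remainder
being uniform for $0\leq x/x'\leq1$, and extend the range of each $t$ to $(0,1]$.
When $\alpha$ is large both steps cost $O(|w|^{K+1})$. The condition $\max t=1$ in a
block is removed on multiplying by the degree of homogeneity of its integrand, a
polynomial in $p,q,\alpha$. What remains is a sum of products of Selberg integrals
and of Selberg averages of monomials in the power sums $\pi_j=\sum t^j$, $j\in\Z$,
with coefficients polynomial in $\kappa_1,\kappa_2$.

The averages are rational. Give $\pi_j$ the weight $|j|$, and integrate by parts in
(\ref{selberg}) along the field $t^j(1-t)$. For a monomial $Q$ this expresses
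$a\langle Q(\pi_{j-1}-\pi_j)\rangle$ through averages of weight at most
${\rm wt}\,Q+\max(|j|,|j-1|)$, with coefficients polynomial in $m$ and $\kappa$.
Choose one such equation for each nonconstant monomial up to a given weight, having
that monomial as the heavier term on its left. The coefficient of $a$ in this linear
system is triangular with diagonal entries $\pm1$, and Cramer's rule applies.

As for the integrals, put $\sigma=\alpha/d$ and
\[
  \Gamma_s(m)=\prod_{j=1}^m\Gamma(s+j\kappa)\,\Gamma(s+1+(j-1)\kappa).
\]
By (\ref{selberg}), a species with $m_l$ points in the first $l$ blocks contributes
\[
  \prod_lS_{m_l-m_{l-1}}(\sigma+\kappa+2\kappa m_{l-1})
  ={\rm const}\prod_l\frac{\Gamma_0(m_l-m_{l-1})\,\Gamma_\sigma(m_l+m_{l-1})}
                          {\Gamma_\sigma(2m_l)},
\]
the constant being independent of the $\delta_l$. The factors from the two species
pair off as $\Gamma^X_s(qi+j)\,\Gamma^Y_s(pi-j)$ with integers $i,j$. Since
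$(qi+j)\kappa_1=(pi-j)\kappa_2+j$, raising $j\geq0$ by one multiplies such a pair by
\[
  \bigl(s+(pi-j)\kappa_2\bigr)_{j+1}\,\bigl(s+1+(pi-j-1)\kappa_2\bigr)_j
\]
in Pochhammer's notation, and symmetrically for $j\leq0$. So the contribution of each
$(\delta_l)$, relative to that of $\delta=0$, is rational, with only $s=\sigma$ in the
denominator. For $s=0$, $i=1$ the multiplier vanishes at $j=p$. Hence the same
rational expression correctly gives zero when a block would need a negative number of
points. This proves (\ref{series}).
\end{proof}

\begin{remark}
The pair $\kappa_1+\kappa_2=1$ and the lattice sum with weights $w^{\delta^2}$ are
the pattern of the blow-up equations of Nakajima and Yoshioka \cite{NY}, in the form
given to them for conformal blocks in \cite{BFL}. Those equations are not used in the
proof.
\end{remark}

It remains to carry the result from the half line to the circle.

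\begin{proposition}\label{circle}
For all positive integers $p,q,n$,
\begin{equation}
  \D_q\,\CE_{qn}\bigl(\tfrac pq\bigr)=\D_p\,\CE_{pn}\bigl(\tfrac qp\bigr)
  =\D_{p+q}\Bigl(\CE_{qn}\bigl(\tfrac p{p+q}\bigr)\cup\CE_{pn}\bigl(\tfrac q{p+q}\bigr)\Bigr).
\label{triple}
\end{equation}
Consequently {\rm(c)} implies {\rm(a)} in Proposition \ref{main}.
\end{proposition}

\begin{proof}
A common factor of $p$ and $q$ amounts to a further decimation, so let them be coprime.
Continue $|e^{i\phi}-1|^{2\kappa}$ as the principal power
$s_\kappa(\phi)=(2\sin\frac\phi2)^{2\kappa}$ on $0<{\rm Re}\,\phi<2\pi$, and extend it
periodically. This function is even, and
\begin{equation}
  s_\kappa(+0+iy)=e^{i\pi\kappa\,{\rm sgn}\,y}\,\bigl|2\sinh\tfrac y2\bigr|^{2\kappa}.
\label{boundary}
\end{equation}
For $\theta_0=\theta_n-2\pi<\theta_1<\dots<\theta_n$ let $C(\theta;\lambda)$ be the
integral of $\prod e^{i\lambda\phi/d}\prod s_\kappa(\phi'-\phi)$ over the configurations
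in $(\theta_0,\theta_n]$ whose $ld$-th angle is $\theta_l$; the second product is over
like pairs. It is entire in $\lambda$, and at $\lambda=0$ it is proportional to the
density of the corresponding member of (\ref{triple}).

Take $\lambda=\alpha+pqn$ with $\alpha$ large, so that the integrand decays as any
${\rm Im}\,\phi\to+\infty$. Deform each arc $(\theta_{l-1},\theta_l)$, through paths of
increasing real part, into the path which rises vertically from $\theta_{l-1}$ and
descends vertically to $\theta_l$. The ordered integrals are unchanged by Stokes'
theorem, because a holomorphic form of top degree vanishes on the faces where two points
coincide. The vertical line over $\theta_l$, taken modulo $2\pi$, now carries the fixed
point, $j_l$ ascending points, and $d-1-j_{l-1}$ descending points, where $j_0=j_n$.

Use the coordinate $t=e^{-{\rm Im}\,\phi}$ on this line, and the algebra above with
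$z=1$. If later points of the path are written on the left, the phase (\ref{boundary})
of a like pair is $e^{-i\pi\kappa}$ times its phase in the word. Up to a factor
depending only on $j$ and on the numbers of each species on the line, $j$ ascending and
$j'$ descending points therefore contribute $\overline{L_j}\,(X(1)+Y(1))\,L_{j'}$, where
$\overline{L_j}$ is the polynomial $L_j$ with $\omega^{-1}$ in place of $\omega$. By
(\ref{exchange}) this is a multiple of
\[
  \bigl(X(1)+\omega^jY(1)\bigr)\prod_{i=-j}^{j'-1}(\eta+\omega^i\xi).
\]
By (\ref{nil}) it vanishes if $j+j'\geq d$. So only terms with $j_l\leq j_{l-1}$ for all
$l$ survive, and going round the circle all the $j_l$ have a common value $j$. The last
display is then a multiple of $\Phi(1)$ with every point $X$ weighted by $\omega^{-j}$.
The total number of points $X$ is fixed, and the shift from $\theta_0$ to $\theta_n$
contributes only $e^{-2\pi i\lambda j/d}$. Thus every surviving term is a multiple,
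independent of $\theta$, of the term $j=0$. In that term we substitute
\[
  s_\kappa(\phi'-\phi)=e^{-i\pi\kappa}e^{i\kappa(\phi'-\phi)}
                       \bigl(1-e^{i(\phi-\phi')}\bigr)^{2\kappa}
\]
and recognise (\ref{P}). The outcome is
\[
  C(\theta;\lambda)={\rm const}\;P(e^{i\theta_1},\dots,e^{i\theta_n})
                    \prod_le^{i(\alpha+pq)\theta_l} .
\]

By Proposition \ref{same}, any two $C,\tilde C$ of the three functions satisfy
$C(\theta;\lambda)\tilde C(\theta';\lambda)=\tilde C(\theta;\lambda)C(\theta';\lambda)$
for large real $\lambda$, and hence at $\lambda=0$. This is (\ref{triple}). Finally
multiply the angles by $n/2\pi$ and let $n\to\infty$. Superposition and decimation are
continuous in law for simple point processes, so
$\Xi(\I_{p,q})=\Xi(\I_{q,p})=\Xi(\II_{p,q})$.
\end{proof}

This completes the proof of Proposition \ref{main}. Taking $r'=k'=1$ in it, we obtain
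every way of producing a single undecimated process.

\begin{corollary}
Apart from the trivial scheme, $\Xi({\bf s})$ is a ${\rm Sine}_\beta$ process if and
only if $\beta=2p$ is an even integer and $\Xi({\bf s})$ is formed as
\[
  \D_p\,S\bigl(\tfrac1p,p\bigr)\qquad\text{or}\qquad
  \D_{p+1}\Bigl(S\bigl(\tfrac p{p+1},1\bigr)\cup S\bigl(\tfrac1{p+1},p\bigr)\Bigr).
\]
\end{corollary}

\begin{remark}
The first alternative is (\ref{forrester}), and the second at $p=1$ is the relation of
Dyson and Gunson. It was conjectured in \cite{Bh} that every third point of three
superposed orthogonal ensembles forms the ensemble with $\beta=3$, and that every
$(m-2)$-th point of $m\geq4$ of them forms the ensemble with $\beta=m-3$. By the
Corollary both statements fail in the bulk limit, and therefore for all large $n$. This
does not bear on their value as approximations.
\end{remark}

\begin{remark}
When $k\geq3$, Proposition \ref{main} says that the counting statistics of
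$\Xi({\bf s})$ determine the period, the number of spectra, and the Dyson index and
density of each. It also shows that (\ref{triple}) contains every such relation between
circular ensembles which holds for arbitrarily large sizes in fixed proportions. It does
not address coincidences at a single finite size, nor constructions in which spectra
already decimated are superposed again.
\end{remark}

\end{document}
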